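# Multilinear smoothing for all non-resonant analytic webs, and polynomial progressions in fractal sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi_1,\dots,\varphi_n$ be real analytic functions. We prove that $\int\prod_j f_j\circ\varphi_j$ is bounded by negative Sobolev norms if and only if there is no nontrivial identity $\sum_j F_j\circ\varphi_j=0$. The number of factors and the dimension are arbitrary. The case of four factors in the plane was conjectured by Christ. As an application, we determine exactly which polynomial progressions are forced by Hausdorff content.

## 1. Introduction

Let $U\subset\mathbb R^d$ be open and connected, let $n\ge2$, and let $\varphi_1,\dots,\varphi_n:U\to\mathbb R$ be nonconstant and real analytic. Put
$$\Lambda_\eta(f_1,\dots,f_n)=\int\prod_{j=1}^n f_j(\varphi_j(x))\,\eta(x)\,dx .$$
Call $(\varphi_j)$ *smoothing* if for every Lipschitz $\eta$ compactly supported in $U$ there are $C,\sigma>0$ such that
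$$|\Lambda_\eta(f)|\le C\lambda^{-\sigma}\prod_j\|f_j\|_\infty \tag{1.1}$$
whenever $\lambda\ge1$ and some $\widehat{f_j}$ is supported in $\{|\xi|\ge\lambda\}$.

A *resonance* is an identity $\sum_jF_j\circ\varphi_j=0$ on some ball, with the $F_j$ analytic and not all constant.

### Previous results

Bourgain [B] proved smoothing for $(x,x+t,x+t^2)$. Joly, Métivier and Rauch [JMR] proved a qualitative statement for three factors in the plane. Christ [C1] proved (1.1) in that setting; see also [CZ].

For $n=4$, $d=2$, Christ [C2, C3] proved (1.1) assuming no resonance, pointwise transversality, and three auxiliary hypotheses. He conjectured [C2, §1.2] that generic transversality suffices and that the auxiliary hypotheses can be omitted.

For more factors, the results known to me concern special translation-invariant families. These include $x+P_j(t)$ with polynomials of distinct degrees [KMPW, KMPWW] and monomial curves [BK, GLZ].

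Krause and de Orellana [KO] deduced polynomial progressions in sets of large Hausdorff content from a smoothing hypothesis. Their polynomials must vanish to distinct orders at $0$. The hypothesis was available for at most three polynomials [HL] and for monomials [BK]. Hong [H] treated distinct degrees on the torus. For certain three-point patterns, Hausdorff dimension alone suffices [Z, CLS].

### New results

**Theorem A.** *The family $(\varphi_j)$ is smoothing if and only if it has no resonance. In that case, for each $\eta$ there are $s>0$ and $p<\infty$ such that*
$$|\Lambda_\eta(f)|\le C\prod_j\|f_j\|_{W^{-s,p}}. \tag{1.2}$$
*If the gradients are pairwise independent on $\operatorname{supp}\eta$, then every $p\in(n/2,\infty)$ is allowed, with $s=s(p)>0$.*

This proves Christ's conjecture and extends it to all $n$ and $d$. Theorem C below is a version for $C^\infty$ maps.

**Theorem B.** *Let $P_1,\dots,P_m$ be real polynomials vanishing at $0$, and let $P_0=0$. The following are equivalent.*

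1. *$P_1,\dots,P_m$ are linearly independent.*
2. *The family $(x+P_j(t))_{0\le j\le m}$ is smoothing.*
3. *For every $a>0$ there is $s<1$ such that every compact $E\subset[0,1]$ with $\mathcal H^s_\infty(E)\ge a$ contains $m+1$ distinct points $x,x+P_1(t),\dots,x+P_m(t)$.*

We do not compute the exponents. We also do not claim the uniformity under rescaling of $t$ that is part of the hypothesis in [KO].

### Method

Following Christ, we reduce (1.1) to showing that
$$\sum_j\xi_j(\varphi_j)\nabla\varphi_j=O(1)$$
has no large solutions on a set of substantial measure. Smooth solutions can be excluded by differentiating repeatedly. Our $\xi_j$ are rough, however, and the equation holds only on a sparse set.

We replace their derivatives by multi-additive *forms*, defined modulo functions that omit a variable (§3). Forms obey a chain rule, but need not be $\mathbb R$-multilinear. The key additional fact is that modules of forms admit no derivations of a certain kind (§4). An algebraic argument then reduces the problem to the finite linear system that governs smooth solutions (§5).

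We borrow several ideas: the decomposition of [CDR, C2], the induction scheme of [Be], dependent random choice [G], quotients of differences from sum-product theory [BKT], and Hyers's doubling argument [Hy]. Almost additive maps play a related role in [HS].

## 2. Reduction to a sublevel set estimate

In §§2–5 the $\varphi_j$ are only assumed to be $C^\infty$, except in the proof of Theorem A. The norm $\|\cdot\|_{\rm Lip}$ includes the supremum norm.

Given vectors $v_i$, write $\partial_B=\prod_{i\in B}\partial_{v_i}$. If $F_j^{(q)}(\varphi_j(x))=c_{j,q}$, then
$$\partial_{v_1}\cdots\partial_{v_p}\sum_jF_j\circ\varphi_j(x)=\sum_j\sum_\pi c_{j,|\pi|}\prod_{B\in\pi}\partial_B\varphi_j(x), \tag{2.1}$$
where $\pi$ runs over partitions of $\{1,\dots,p\}$. Let $T_D(x)$ be the linear map sending $(c_{j,q})_{1\le q\le D}$ to the right sides of (2.1), for all $1\le p\le D$ and all coordinate vectors $v_i$.

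Say that vectors $v_i$ *isolate $j$* at $x$ if $\partial_{v_i}\varphi_j(x)=1$ for all $i$, while each $j'\ne j$ has $\partial_{v_i}\varphi_{j'}(x)=0$ for some $i$. If the gradients are pairwise independent, $n-1$ vectors suffice. Using such vectors in (2.1) shows:

**(S)** For $p\ge n$, each $c_{j,p}$ is a linear combination of the entries of $T_p(x)c$ and the $c_{j',q}$ with $q<p$.

Fix a compact $X\subset U$ and $D\ge n$. For $\Theta\ge2$, let $X_\Theta$ be the set of $x\in X$ where all of the following are at least $1/\Theta$: each $|\nabla\varphi_j|$, each $|\nabla\varphi_i\wedge\nabla\varphi_j|$ with $i\ne j$, and the least singular value of $T_D(x)$. By (S), for each fixed $D'\ge D$, the map $T_{D'}(x)$ has a left inverse of norm at most $\Theta^{O(1)}$ on $X_\Theta$.

**Theorem C.** *There are $C,\sigma>0$ such that, for every $\Theta\ge2$ and every $\eta$ supported in $X_\Theta$, (1.1) holds with constant $\Theta^C\|\eta\|_{\rm Lip}$.*

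**Theorem D.** *For each $A_0$ there are $C,c>0$ such that, if $R,\Theta\ge2$ and $\xi_j:\mathbb R\to\mathbb R$ satisfy $\|\xi_j\|_{\rm Lip}\le R^{A_0}$, then*
$$\Big|\Big\{x\in X_\Theta:\ \Big|\sum_j\xi_j(\varphi_j(x))\nabla\varphi_j(x)\Big|\le1,\ \ \max_j|\xi_j(\varphi_j(x))|\ge R\Big\}\Big|\le\Theta^CR^{-c}.$$

Let $S_k$ be a smooth projection to frequencies $\lesssim2^k$. We will use
$$\Lambda_\eta(f)=\Lambda_\eta(S_0f)+\sum_{k\ge0}\big(\Lambda_\eta(S_{k+1}f)-\Lambda_\eta(S_kf)\big). \tag{2.2}$$
The $k$th summand is a sum of $n$ terms. In each, all entries have frequency $\lesssim2^k$ and one has frequency $\sim2^k$.

### Theorem D implies Theorem C

This follows the scheme of [C2]. Implicit constants may be powers of $\Theta$. We may assume that $\|\eta\|_{\rm Lip}\le1$ and that $\lambda$ exceeds a large power of $\Theta$.

We induct on $n$. The case $n=1$ is an integration by parts. For $n\ge2$, the inductive hypothesis applies on $X_\Theta$ to every subfamily of $n-1$ maps. Splitting a function at frequency $|h|^{-1/2}$ then shows that translating one bounded entry of such a form by $h$ changes it by $O(|h|^{\sigma'})$ times the Lipschitz norm of the cutoff.

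Let $N=\lambda^{c_0}$ and $r=N/\lambda$, with $c_0>0$ so small that $rN^3\le1$ and $N^{2d+3}r^{\sigma'}\le1$. With averages over $[0,r]$, put
$$\|f\|_{(\lambda)}=\|f\|_\infty+\lambda^{-1}\|f'\|_\infty,\qquad \|f\|_*^2=\sup_y\mathbb E_{s,s'}\big|\mathbb E_hf(y+s+h)\overline{f(y+s'+h)}\big|.$$
We claim that, for each $j$,
$$|\Lambda_\eta(f)|\lesssim\big(\|f_j\|_*+N^{-1/2}\|f_j\|_{(\lambda)}\big)\prod_{l\ne j}\|f_l\|_{(\lambda)}. \tag{2.3}$$

Normalize all $\|f_l\|_{(\lambda)}=1$ and fix $i\ne j$. Write $\eta=\sum\eta_Q$ using a partition of unity at scale $N^{-2}$. At a point of $\operatorname{supp}\eta_Q$, choose $v_Q$ such that the numbers $b_{l,Q}=\partial_{v_Q}\varphi_l$ satisfy $b_{i,Q}=0$ and $b_{j,Q}=1$. Translating $x$ by $sv_Q$ gives
$$\Lambda_\eta(f)=\sum_Q\int\eta_Q\,f_i(\varphi_i)\,\mathbb E_s\prod_{l\ne i}f_l(\varphi_l+sb_{l,Q})\,dx+O(N^{-1}).$$
Cauchy–Schwarz removes $f_i$. It leaves $(n-1)$-linear forms with cutoffs $|\eta_Q|$ and $j$th entry $f_j(\cdot+s)\overline{f_j(\cdot+s')}$. Averaging that entry over translations $h\in[0,r]$ costs $O(N^{2d+2}r^{\sigma'})=O(N^{-1})$ in total. Bounding the other entries by $1$ proves (2.3).

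By (2.2), we may assume that $|f_j|\le1$, that all frequencies are $\lesssim\lambda$, and that $f_1$ has frequency $\sim\lambda$. Take $\psi\in C_c^\infty(-1,1)$ with $\sum_m\psi(\cdot-m)^2=1$. Local Fourier series give
$$f_j(y)=\sum_{m,k}c_{j,m,k}\,\psi(y/r-m)\exp(\mathrm i\pi ky/r),\qquad\sum_k|c_{j,m,k}|^2\lesssim1.$$
Let $\delta$ be a small negative power of $N$, and put $\delta_j=\delta^{4^j}$. Let $f_j^\sharp$ collect the terms with $|c_{j,m,k}|\ge\delta_j$, and let $f_j^\flat=f_j-f_j^\sharp$. By the decay of $\widehat\psi$, the collected terms have $|k|\lesssim N$, and $|k|\sim N$ if $j=1$. Thus both pieces have $(\lambda)$-norm $O(\delta_j^{-1})$.

On any interval of length $2$, the function $f_j^\flat(r\,\cdot)$ agrees with some $g$ satisfying $\|g\|_2\lesssim1$ and $\|\widehat g\|_\infty\lesssim\delta_j$. The operator $T$ on $L^2[0,1]$ with kernel $g(y+s+h)$ therefore has $\|TT^*\|_{HS}\le\|T\|\,\|T\|_{HS}\lesssim\delta_j$. Hence $\|f_j^\flat\|_*\lesssim\delta_j^{1/2}$.

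Replace $f_1,\dots,f_n$ by their sharp parts, in that order. By (2.3),
$$|\Lambda_\eta(f)-\Lambda_\eta(f^\sharp)|\lesssim\delta+\delta^{-O(1)}N^{-1/2}.$$

Separating the classes of $m$ modulo $3$, write $f_j^\sharp$ as a sum of $O(\delta_j^{-2})$ functions $a_j(y)\exp(\mathrm ik_j(y)y/r)$. Here $|a_j|+r|a_j'|\lesssim1$ and $|k_j|+r|k_j'|\lesssim N$. Moreover $k_j$ is locally constant near $\operatorname{supp}a_j$, and $|k_1|\sim N$ on $\operatorname{supp}a_1$.

For one choice of these functions, let $H$ be the integrand of $\Lambda_\eta$ and let $\zeta=\sum_j k_j(\varphi_j)\nabla\varphi_j$. On $\operatorname{supp}H$ we have $\zeta H=-\mathrm ir\nabla H+O(1)$ and $|\nabla\zeta|\lesssim N$. Insert
$$1=\frac N{N+|\zeta|^2}+\zeta\cdot\frac\zeta{N+|\zeta|^2}$$
and integrate the second term by parts. This gives
$$\Big|\int H\Big|\lesssim N^{-1/2}+\big|\{H\ne0,\ |\zeta|\le N^{3/4}\}\big|\lesssim N^{-c},$$
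by Theorem D with $\xi_j=N^{-3/4}k_j$ and $R=N^{1/5}$. So $|\Lambda_\eta(f)|\lesssim\delta+\delta^{-O(1)}N^{-c}$, and a suitable choice of $\delta$ finishes the proof. ∎

### Theorem C implies Theorem A

Suppose there is a resonance. Shrink its ball so that, say, $F_1'\circ\varphi_1\ne0$ there. Take $f_j=\chi_j\exp(\mathrm i\tau F_j)$ with smooth cutoffs $\chi_j$, and a nonzero $\eta\ge0$ supported where all $\chi_j\circ\varphi_j=1$. Then $\Lambda_\eta(f)=\int\eta$. But the part of $f_1$ at frequencies $\lesssim\sqrt\tau$ tends uniformly to zero as $\tau\to\infty$. So (1.1) fails.

Now suppose there is no resonance. No two gradients are everywhere dependent, so they are pairwise independent at some point $x$. By (S), truncation $\ker T_{D+1}(x)\to\ker T_D(x)$ is injective for $D\ge n$. If all these kernels were nonzero, they would stabilize and give a formal power series resonance.

Such series converge. Indeed, apply $n-1$ analytic vector fields isolating $j$ to the formal identity. This expresses $F_j^{(n-1)}\circ\varphi_j$ through lower derivatives, with analytic coefficients. On a generic line through $x$, the vector $(F_j^{(q)}\circ\varphi_j)_{j,\,q\le n-2}$ thus solves a nonsingular analytic linear ODE, whose formal solutions converge.

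Hence $T_D(x)$ is injective for some $D\ge n$, and
$$P=\det(T_D^*T_D)\prod_{i<j}|\nabla\varphi_i\wedge\nabla\varphi_j|^2$$
is a nonzero analytic function. On $X=\operatorname{supp}\eta$ we have $|\{P\le2\kappa\}|\lesssim\kappa^c$ and $\{P\ge\kappa\}\subset X_{C/\kappa}$. Cut $\eta$ off to the second set, with $\kappa$ a small negative power of $\lambda$. Theorem C gives (1.1).

Bernstein's inequality and (2.2) give (1.2) when $n(s+1/p)<\sigma$. Under transversality, $\Lambda_\eta$ is bounded with any two entries in $L^1$ and the rest in $L^\infty$, hence on $(L^{n/2})^n$. Interpolating the $k$th summand of (2.2) gives exponential decay in $k$ on $(L^p)^n$ for every $p>n/2$. This proves the last assertion. ∎

## 3. Forms

### Conventions

In §§3–5, everything depends on an integer $\nu\to\infty$, except exponents and combinatorial data. Fix $\rho=\rho_\nu\to0$. Write

- $a\lessapprox1$ if $|a|\le\rho^{-o(1)}$;
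- $a\gtrapprox1$ if $1/a\lessapprox1$;
- $a\simeq b$ if $a-b\lessapprox1$.

Let $\mathcal O$ be the ring of real sequences $a\lessapprox1$. Bounds are uniform in the variables present. If a numerical bound $\lessapprox1$ holds for every sequence of parameter values, then it holds uniformly: choose a nearly worst value for each $\nu$.

A set is *bounded* if its coordinates are $\lessapprox1$. It is *large* if it is bounded, Borel, and of measure $\gtrapprox1$. We use the following facts freely.

- If $\lessapprox1$ Borel sets cover a large set, one of them meets it in a large set.
- A large set in a product has large fibres over a large set, and conversely. To *fix* a variable means to choose a value with a large fibre.
- If $\Omega$ is a large set of points $(p,t)$, with $t=(t_i)_{i\in I}$, then for a large set of $(p,t,t')$ all vertices $(p,t_C,t'_{I\setminus C})$, $C\subset I$, lie in $\Omega$. This is repeated Cauchy–Schwarz.

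A function is *nice* if its Lipschitz norm is at most $\rho^{-O(1)}$. A Borel function is *tame* if each bounded set can be divided into $\lessapprox1$ pieces on which it agrees with uniformly nice functions.

Consider a function $G(p,t)$. Call the $t_i$ *slots* and $p$ a *parameter*. A slot may be a vector. A function is *split* if it has the form $\sum_{i\in I}G_i$, with $G_i$ nice and independent of $t_i$.

We say that $G$ is *null in $t$* on a bounded set if there is a list of $\lessapprox1$ split functions such that, at each point of the set, $G\simeq$ some member of the list. On an unbounded set, we require this on every bounded subset. If no set is named, we mean the whole space.

Sums of null functions are null. A tame function omitting a slot is null. Nullity survives fixing parameters, and bounded tame substitutions $p=p(\tilde p)$, $t_i=t_i(\tilde p,\tilde t_i)$.

**Lemma 3.1 (sampling).** *Let $G(p,t)$ be tame and $\Omega$ bounded. Introduce an extra parameter $w$. Suppose $G$ is null in $t$ on a bounded set of $(p,w,t)$ whose fibres over the points of $\Omega$ are uniformly large. Then $G$ is null on $\Omega$.*

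*Proof.* Divide $\Omega$ into $\rho^{-O(1)}$ cells on which $G$ and, for each $w$, all members of the list vary by at most $1$. Choose a point in each cell. By the union bound, some $\lessapprox1$ randomly chosen values of $w$ meet the fibres over all these points. Freeze $w$ at those values in the list. ∎

Define
$$\square_CG=\sum_{C'\subset C}(-1)^{|C\setminus C'|}G(p,t_{C'},t'_{I\setminus C'}),$$
so that $G(p,t)=\sum_{C\subset I}\square_CG$.

**Lemma 3.2.** *Let $\mathfrak F$ be a family of nonempty subsets of $I$. Suppose a tame $G$ is null in $t_B$ on a large set $\Omega$, for every $B\in\mathfrak F$. Then, on a large subset of $\Omega$,*
$$G\simeq\sum_CG_C(p,t_C),$$
*where the $G_C$ are tame and $C$ runs over the sets containing no member of $\mathfrak F$.*

*Proof.* Pass to a large subset on which a single split function is used for each $B$. For a large set of $(p,t,t')$, all vertices lie in this subset. There $\square_CG\lessapprox1$ whenever $C$ contains some $B\in\mathfrak F$. Fix $t'$. ∎

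The same argument gives the **box test** for tame $G$. If $G$ is null on a large $\Omega$, then $\square_IG\lessapprox1$ for a large set of boxes with vertices in $\Omega$. Conversely, if $\square_IG\lessapprox1$ on a large set, then $G$ is null on a large set.

**Definition.** A *form* is a tame function $M(t)$ such that $M(t+c)-M(t)$ is null in $t$, with parameter $c$.

**Lemma 3.3.**

*(a) A form that is null on a large set is null.*

*(b) If $M$ is a form, then $M(a+a',t')-M(a,t')-M(a',t')$ is null in $((a,a'),t')$, where $(a,a')$ is a single slot.*

*(c) Let $G$ be tame. Suppose $G(t+c)-G(t)$ is null in $t$ on a large set of $(c,t)$ with $t\in\Omega$. Then $G-M$ is null on a large subset of $\Omega$, for some form $M$.*

*Proof.* (a) Write $M(t)=M(t+c)-(M(t+c)-M(t))$. Apply Lemma 3.1 to the set where $t+c$ lies in the given large set.

(b) The expression is null in $(a,t')$ and in $(a',t')$. By Lemma 3.2 it is null in $((a,a'),t')$ on a large set. It is a form in these slots, so (a) applies.

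(c) Join $t$ to $t+c$ for each of the given pairs. Normalize the two vertex boxes to have measure one. The resulting bipartite graph has density $\alpha\gtrapprox1$.

Call two left vertices a *bad pair* if their common neighbourhood has measure less than $\alpha^2/20$. By averaging, some right vertex has a neighbourhood $V$ with
$$|V|^2-10\,|\{\text{bad pairs in }V\}|\ge\alpha^2/2.$$
Let $\Omega'$ consist of the points of $V$ that form bad pairs with at most a third of $V$. It is large. Any two of its points have a third of $V$ as common good partners, so they are joined by a uniformly large set of paths of length four.

Write the intermediate vertices of a path from $t$ to $t+c$ as $t+w_1,t+w_2,t+w_3$. Sum along the path and apply Lemma 3.1. We find that $G(t+c)-G(t)$ is null on $\{t,t+c\in\Omega'\}$.

Shrink $\Omega'$ so that $G$ agrees there with a nice function $G_0$. For a large constant $A$, the same conclusion holds for $G_0$ on the $\rho^A$-neighbourhood $\Omega''$ of $\Omega'$. By the union bound on a fine grid, $\lessapprox1$ random translates of $\Omega''$ cover the unit cube. Adding integer translations, we get a Borel function $c(t)$ with $t+c(t)\in\Omega''$ that takes $\lessapprox1$ values on bounded sets. Then $M(t)=G_0(t+c(t))$ is a form, and $G-M$ is null on $\Omega'$. ∎

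### Modules of forms

Let $\mathcal M_I$ be the group of forms with scalar slots indexed by $I$, modulo null forms. For $b\in\mathcal O$, let $b^{(i)}$ act by the substitution $t_i\mapsto bt_i$. By Lemma 3.3(b), this makes $\mathcal M_I$ a module over the commutative ring $\bigotimes_{i\in I}\mathcal O$, the tensor product being over $\mathbb Z$.

Let $\mathfrak a_{ii'}$ be the ideal generated by all $b^{(i)}-b^{(i')}$. Thus $\mathfrak a_{ii'}M=0$ means that scalars can be moved between these two slots.

Write $t^B=\prod_{i\in B}t_i$. For a partition $\pi$ of $I$ and $M\in\mathcal M_\pi$, put
$$\pi^*M(t)=M\big((t^B)_{B\in\pi}\big).$$
This is a form. To see this, expand $(t+c)^B$ using Lemma 3.3(b); every term except the leading one omits a variable. Null forms pull back to null forms.

If $i$ lies in the block $B$, then $b^{(i)}\pi^*=\pi^*b^{(B)}$. So $\vartheta\,\pi^*=\pi^*\bar\vartheta$ for every ring element $\vartheta$, where $\bar\vartheta$ is obtained by replacing slots by their blocks.

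**Lemma 3.4.**

*(a) The map $\pi^*:\mathcal M_\pi\to\mathcal M_I$ is injective.*

*(b) If $\mathfrak a_{12}M=0$, then $M(bt_1,t_2,\dots)$ and $M(t_1,bt_2,\dots)$ are equal as forms with an additional slot $b$.*

*Proof.* (a) It suffices to treat one merger. Suppose $M(bt_1,t')$ is null in $(b,t_1,t')$. Choose a large set on which a single split function is used. By Cauchy–Schwarz, there are $b,b'$ with $|b-b'|\gtrapprox1$ whose fibres have large intersection. Subtracting cancels the term omitting $b$. By Lemma 3.3, $(b-b')^{(1)}M=0$. Since $b-b'$ is a unit, $M=0$.

(b) Apply the box test to the difference on the unit cube, for each $b\in[0,1]$. The resulting bounds are uniform in $b$. The converse box test shows that the difference is null on a large set of $(b,t)$. Now apply Lemma 3.3(a). ∎

## 4. Absence of derivations

**Proposition 4.1.** *If $M\in\mathcal M_I$ and $\mathfrak a_{12}^2M=0$, then $\mathfrak a_{12}M=0$.*

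We need the following observation.

**(Q)** If $B\subset\mathbb R$ is large, then every $c\in\mathcal O$ equals $(b_1-b_2)/(b_3-b_4)$ for some $b_i\in B$ with $|b_3-b_4|\gtrapprox1$.

This holds because the map $(b,b')\mapsto b-cb'$ has a large fibre in $B\times B$.

We first treat scalar derivations.

**Lemma 4.2.** *Let $g$ be tame. Suppose that, for a large set of $(b,a_1,a_2,a_3)\in[1,2]^4$,*
$$\begin{aligned}g(b+a_1)&\simeq g(b)+g(a_1),\\ g(ba_2)&\simeq b\,g(a_2)+a_2\,g(b),\\ g((b+1)a_3)&\simeq(b+1)g(a_3)+a_3\,g(b).\end{aligned} \tag{4.1}$$
*Then $g(b)\lessapprox1$ for a large set of the $b$ occurring in these quadruples.*

*Proof.* Let $B$ be a large set of $b$ with large fibres. Use Cauchy–Schwarz to compare two instances of the first relation having the same sum, and fix one of the two values of $a_1$. This shows that $g(b+c)-g(b)$ is null in $b$ on a large set with $b\in B$. By Lemma 3.3(c), $g\simeq\phi+\gamma$ on a large $B_1\subset B$, for some form $\phi$ and some constant $\gamma$.

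In the same way, compare instances of the other two relations having the same product. For $\epsilon\in\{0,1\}$ and any large $B'\subset B$, we obtain a function $\kappa$ of size at most $\rho^{-O(1)}$ such that
$$\frac{g(b')}{b'+\epsilon}-\frac{g(b)}{b+\epsilon}\simeq\kappa(c),\qquad b'+\epsilon=c(b+\epsilon),\quad b,b'\in B', \tag{4.2}$$
for a large set of $(b,c)$.

Take $\epsilon=0$ and $B'=B_1$. By Lemma 3.3(a), for every $c$ in a large set,
$$\phi(cb)-c\phi(b)-\delta(c)b\quad\text{is null in }b, \tag{4.3}$$
where $\delta(c)=c\kappa(c)$.

The set of $c\in\mathcal O$ for which (4.3) holds with some $\delta(c)$ is closed under subtraction, multiplication and inversion of units. The corresponding values are
$$\delta(c)-\delta(c'),\qquad c\,\delta(c')+c'\delta(c),\qquad-\delta(c)/c^2.$$
By (Q), this set is all of $\mathcal O$. The function $\delta b$ is null only if $\delta\lessapprox1$, so $\delta(c)$ is unique up to $\simeq$. Also $\delta(1)\simeq0$.

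For each $\nu$ and each $c\in[0,1)$, now choose $\delta(c)$ so that the values of (4.3) on $[0,1]$ lie within distance $K$ of a set of $K$ numbers, with the integer $K$ minimal. Then $K\lessapprox1$ uniformly, and $\delta$ is a bounded function for each $\nu$. Moreover $2\delta(c)\simeq\delta(\{2c\})$ uniformly, where braces denote the fractional part. Taking suprema gives $\sup|\delta|\lessapprox1$.

Thus $\kappa(c)\lessapprox1$ on our large set of $c$. Fixing $b$ in (4.2), we get $g(b')\simeq\alpha b'$ on a large $B_2\subset B_1$, for some constant $\alpha$.

Finally use (4.2) with $\epsilon=1$ and $B'=B_2$. It says that $\alpha(1-c^{-1})/(b+1)\simeq\kappa(c)$ on a large set. Choose $c$ with $|c-1|\gtrapprox1$, and two values of $b$ at distance $\gtrapprox1$. This gives $\alpha\lessapprox1$. ∎

*Proof of Proposition 4.1.* Put $\Delta_b=(b^{(1)}-b^{(2)})M$, and let $\mathcal O$ act through slot $1$. Since $\mathfrak a_{12}\Delta_b=0$,
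$$\Delta_{b+b'}=\Delta_b+\Delta_{b'},\qquad\Delta_{bb'}=b\Delta_{b'}+b'\Delta_b,\qquad\Delta_1=0. \tag{4.4}$$
By (Q), it suffices to show that $\Delta_b=0$ for a large set of $b$. We convert these forms into scalars by sampling their Fourier transforms.

Write the variables as $(u,p)$, where $u=t_1$. Let $\omega=(\theta,p,p')$ be random, with $p,p'$ uniform in the unit cube and $\theta$ of density $\frac12\exp(-|\theta|)$. Let $h_b(u)$ be the box difference of $\Delta_b(u,\cdot)$ between $p$ and $p'$. Let $\mu_b^\omega$ be the probability measure whose density is the normalized squared modulus of the Fourier transform of $1_{[0,1]}\exp(\mathrm i\theta h_b)$.

Given $\omega$, take independent $\chi_1,\dots,\chi_q$ with laws $\mu_{b_1}^\omega,\dots,\mu_{b_q}^\omega$. Let $L$ be a matrix with $q$ columns and entries $O(1)$. Let $w$ have independent coordinates distributed like $\theta$. Since $\mathbb E\exp(\mathrm i\theta z)=(1+z^2)^{-1}$, Plancherel gives
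$$\mathbb E\prod_s\frac1{1+(L\chi)_s^2}=\mathbb E_{w,p,p'}\int_{u,\ u+L^Tw\,\in[0,1]^q}\frac{du}{1+Z^2}, \tag{4.5}$$
where
$$Z=\sum_i\big(h_{b_i}(u_i+(L^Tw)_i)-h_{b_i}(u_i)\big).$$
This identity has two consequences.

*(i) If $\sum_iL_{si}\Delta_{b_i}=0$ for every $s$, then $L\chi\lessapprox1$ with probability $\gtrapprox1$.*

Fix $u\in[\frac13,\frac23]^q$. By Lemma 3.3(b), the function $\sum_i\Delta_{b_i}(u_i+(L^Tw)_i,p)$ is null in $(w,p)$, where $w$ is a single slot. Apply the box test with $w,w'$ in a small fixed ball. The bounds are uniform in $u$. Change variables to $u+L^Tw'$ and $w-w'$. We see that $Z\lessapprox1$ on a set of weight $\gtrapprox1$ in (4.5), which proves (i).

*(ii) If a sample from $\mu_b^\omega$ is $\lessapprox1$ with overall probability $\gtrapprox1$, then $\Delta_b=0$.*

Use (4.5) with $q=1$ and $L=1$, then the box test and Lemma 3.3(a).

Since $M$ is tame, there is a constant $A$ such that $\rho^A$, acting through any slot, annihilates $M$. Hence $\rho^A\Delta_b=0$, and $\Delta_b=\Delta_{b'}$ whenever $|b-b'|\le\rho^A$.

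Divide $[1,6]$ into intervals of length $\rho^A$. Given $\omega$, let $g$ be constant on each interval, with value sampled independently from $\mu^\omega_b$ for $b$ the left endpoint. Reset to zero any value of modulus exceeding $\rho^{-A-1}$. Then $g$ is tame.

Outside a set of quadruples of polynomially small measure, the seven arguments in (4.1) lie in distinct intervals. Apply (i) to the three corresponding relations from (4.4), together with the seven relations $\rho^A\Delta_{b_i}=0$. For each such quadruple, with probability $\gtrapprox1$, (4.1) holds and none of the seven values was reset.

By Fubini, with probability $\gtrapprox1$ this happens for a large set of quadruples, and then Lemma 4.2 applies. By Fubini again, the hypothesis of (ii) holds for a large set of $b$. ∎

## 5. Proof of Theorem D

Suppose the theorem fails with $C=\nu$ and $c=1/\nu$ for every $\nu$. Then $R\to\infty$, $\Theta=R^{o(1)}$, and the sublevel set has measure at least $R^{-o(1)}$. Put
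$$w_0=n^2D+n,\qquad\rho=R^{-1/(w_0+1)}.$$
Choose a point of the sublevel set such that the set has relative measure $\gtrapprox1$ in the surrounding ball of radius $\rho^n$. Translate so that this point is $0$ and $\varphi_j(0)=0$.

From now on, "bounded" and "large" for the variables $x\in\mathbb R^d$ and $y\in\mathbb R$ refer to $\rho^{-n}x$ and $\rho^{-n}y$. Let $E$ be a large compact subset of the sublevel set. To *refine* $E$ is to replace it by a large compact subset. We will do this a bounded number of times.

All derivatives of the $\varphi_j$ are $\lessapprox1$, and $|\nabla\varphi_j|\gtrapprox1$ on bounded sets. So $\varphi_j$ can be used as a coordinate without affecting largeness. Isolating vectors at $0$, and left inverses of $T_{D'}(0)$ for $D'\ge D$, can be taken with entries in $\mathcal O$.

### 5.1. Derivatives of $\xi_j$

An *index* is a tuple $e=(e_i)_{i\in I}$ of integers $e_i\ge n$, where $I$ has a distinguished element $0$. Write $e(B)=\sum_{i\in B}e_i$, and call $|e|=e(I)$ the *weight*. Put
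$$\ell_e(t)=\sum_{i\ne0}\rho^{e_i}t_i,\qquad G_j^e(y,t)=\rho^{e_0}t_0\,\xi_j(y+\ell_e(t)).$$

A form $M$ *represents* $(j,e)$ if $G_j^e-M$ is null in $t$ on $\{y+\ell_e(t)\in\varphi_j(E)\}$. Such a form is unique in $\mathcal M_I$, by fixing $y$ and using Lemma 3.3(a). It still represents $(j,e)$ after refinement.

Call $e$ *trivial* if $0$ represents $(j,e)$ for every $j$. Triviality is preserved by increasing an entry or adding a slot.

We will prove that, after refinement, every index of weight at least $w_0$ is trivial. For the one-slot index $(w_0)$ this gives $\rho^{w_0}\xi_j\lessapprox1$ on $\varphi_j(E)$ for every $j$. That contradicts $\max_j|\xi_j\circ\varphi_j|\ge\rho^{-w_0-1}$ on $E$.

The substitution
$$(y,t)\mapsto(y-\ell_e(c),\,t+c) \tag{5.1}$$
changes $G_j^e$ by a function independent of $t_0$. So it changes $G_j^e-M$ by a null function, for any form $M$.

At each stage, $Y_j$ denotes a large set over which the fibres of $\varphi_j|_E$ are uniformly large.

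**Lemma 5.1.** *Let $M$ be a form. If $G_j^e-M$ is null in $t$ on a large subset of $\{y+\ell_e(t)\in Y_j\}$, then $M$ represents $(j,e)$ after refinement.*

*Proof.* Under the map $y+\ell_e(t)$, the subset has large fibres over a large $Y'\subset Y_j$. Any bounded point with $y+\ell_e(t)\in Y'$ is moved into the subset by (5.1), for a uniformly large set of $c$. Apply Lemma 3.1, and refine $E$ inside $\varphi_j^{-1}(Y')$. ∎

### 5.2. The chain rule

Fix an index $e$ and vectors $v_i\lessapprox1$. Put
$$z=x+\sum_{i\ne0}\rho^{e_i}t_iv_i,\qquad H_j(x,t)=\rho^{e_0}t_0\,\partial_{v_0}\varphi_j(z)\,\xi_j(\varphi_j(z)).$$
The set $\mathcal Z=\{(x,t):t\in[0,1]^I,\ z\in E\}$ is large, and
$$\sum_jH_j\lessapprox1\quad\text{on }\mathcal Z. \tag{5.2}$$

Fix $j$. For nonempty $B\subset I$, define $u_B(x,t_B)$ by taking the iterated difference at $x$ with increments $\rho^{e_i}t_iv_i$, $i\in B\setminus\{0\}$. If $0\notin B$, apply this difference to $\varphi_j$. If $0\in B$, apply it to $\rho^{e_0}t_0\partial_{v_0}\varphi_j$. Then
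$$H_j=\Big(\sum_{B\ni0}u_B\Big)\,\xi_j\Big(\varphi_j(x)+\sum_{B\not\ni0}u_B\Big).$$
On bounded sets, Taylor's theorem gives
$$u_B=\rho^{e(B)}\big(t^B\partial_B\varphi_j(0)+\rho^n\varepsilon_B(x,t_B)\big),\qquad\varepsilon_B\lessapprox1. \tag{5.3}$$
Choose integers $e_B\ge n$ such that $\tau_B(x,t)=\rho^{-e_B}u_B\lessapprox1$.

A *cover* is a family $\mathcal B$ of subsets of $I$, minimal subject to having union $I$, with exactly one member containing $0$. It defines an index $(e_B)_{B\in\mathcal B}$, in which that member is distinguished.

**Lemma 5.2.** *Suppose that, for every cover $\mathcal B$, a form $M_{\mathcal B}$ represents $(j,(e_B)_{B\in\mathcal B})$. Then every large $\mathcal Z'\subset\mathcal Z$ has a large subset on which*
$$H_j-\sum_{\mathcal B}M_{\mathcal B}\big((\tau_B(x,t))_{B\in\mathcal B}\big)$$
*is null in $t$.*

*Proof.* Fix $B_0\ni0$. Let $\mathcal A$ consist of $B_0$ and all nonempty subsets of $I\setminus\{0\}$, and let $e'=(e_B)_{B\in\mathcal A}$. Treating the $\tau_B$ as independent variables, put
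$$G(y,\tau)=G_j^{e'}(y,\tau)-\sum_{\text{covers }\mathcal B\subset\mathcal A}M_{\mathcal B}(\tau_{\mathcal B}).$$
The function in the lemma is the sum over $B_0$ of $G(\varphi_j(x),\tau(x,t))$. We treat these summands in turn.

On $\{y+\ell_{e'}(\tau)\in\varphi_j(E)\}$, the function $G$ is null in $\tau_{\mathcal B}$ for each cover $\mathcal B\subset\mathcal A$. Indeed, the remaining variables can be absorbed into $y$, and every other cover omits a member of $\mathcal B$.

On $\mathcal Z'\times[0,1]^{\mathcal A}$, consider
$$\Phi(x,t,s)=\big(\varphi_j(x)-\ell_{e'}(s),\ \tau(x,t)+s\big).$$
Use the coordinates $(z,t,\tau(x,t)+s)$ on the source and $(y+\ell_{e'}(\tau),\tau)$ on the target. Both changes preserve measure, and $\Phi$ becomes $(z,t,\tau)\mapsto(\varphi_j(z),\tau)$. So $\Phi$ has large fibres over a large set.

Apply Lemma 3.2 on that set, pull back, and fix $s$. On a large subset of $\mathcal Z'$ we get $G\circ\Phi\simeq\sum_{\mathcal C}G_{\mathcal C}\circ\Phi$, where no $\mathcal C$ contains a cover. Thus $\bigcup\mathcal C\ne I$, and each term omits some $t_i$. So $G\circ\Phi$ is null in $t$ there.

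Finally, set $s=0$. This changes the first term of $G\circ\Phi$ by a function omitting $t_0$. It changes each $M_{\mathcal B}$ by a function null in $\tau_{\mathcal B}$, which is null in $t$ because $\mathcal B$ is minimal. ∎

### 5.3. Indices of large weight are trivial

Choose an integer $A$ with $\|\xi_j\|_{\rm Lip}\le\rho^{-A}$. An index with some $e_i\ge A$ is trivial, as one sees by setting $t_i=0$.

We show by induction on $k$ that, after refinement, all indices of weight at least $nA$ with at most $k$ slots are trivial. For $k\le n$ this follows from the previous observation. For $k>n$, only finitely many indices with $k$ slots remain, and we treat them in decreasing order of weight.

Fix such an index $e$, and fix $j$. Change coordinates so that $\varphi_j(x)=x_1$. This preserves the bounds used in §5.2. Choose vectors $v_i$, $i\ne0$, isolating $j$ at $0$, and choose $v_0$ with first coordinate $1$. Then $H_j=G_j^e(x_1,t)$.

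For $j'\ne j$, pick $i\ne0$ with $\partial_{v_i}\varphi_{j'}(0)=0$. By (5.3), when applying Lemma 5.2 to $j'$ we may take $e_{\{i\}}=e_i+n$, and $e_B=e(B)$ for all other $B$.

The cover by singletons then gives an index with $k$ slots and weight greater than $|e|$. Each member of a cover contains an element lying in no other member. So every other cover has fewer than $k$ members, and its weight is at least $|e|$. All these indices are already trivial.

Start from the large set $\mathcal Z\cap\{\varphi_j(z)\in Y_j\}$ and apply Lemma 5.2 successively to each $j'\ne j$. By (5.2), $H_j$ is null on a large subset. Fix $x_2,\dots,x_d$ and apply Lemma 5.1 with $M=0$. Doing this for each $j$ completes the induction step.

Stop at $k=nA$. Since adding slots preserves triviality, all indices of weight at least $nA$ are now trivial.

### 5.4. The forms of highest weight

Suppose that $w\ge w_0$ and that all indices of weight greater than $w$ are trivial. It remains to show that, after refinement, those of weight $w$ are trivial too.

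Let $|e|>w-n$. Adding a slot with entry $n$ gives a trivial index. Therefore $G_j^e$ is null on $\{y+\ell_e(t)\in\varphi_j(E)\}$ when $y$ is counted as an additional slot.

Hence there are a nice function $N(t)$ and a large $P\subset\{y+\ell_e(t)\in Y_j\}$ on which $G_j^e-N$ is null in $t$. We may assume that all nonempty fibres of $P$ over $t$ are uniformly large.

By Cauchy–Schwarz, for a large set of $(y,t,c)$, both $(y,t)$ and its image under (5.1) lie in $P$. On this set $N(t+c)-N(t)$ is null in $t$. Fix $y$ and apply Lemma 3.3(c). We get a form $M$ such that $G_j^e-M$ is null on a large subset of $P$. Now Lemma 5.1 applies.

After finitely many refinements, every $(j,e)$ with $|e|>w-n$ is thus represented by some $M_j^e\in\mathcal M_I$. By uniqueness,
$$\rho^{(i)}M_j^e=M_j^{e+\mathbf 1_i},\qquad M_j^e=0\ \text{ if }|e|>w. \tag{5.4}$$
In particular $\rho^n$, acting through any slot, annihilates all these forms.

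For a partition $\pi$, write $e/\pi=(e(B))_{B\in\pi}$. Apply Lemma 5.2 to each $j$, with $e_B=e(B)$. A cover that is not a partition has weight at least $|e|+n>w$, so it contributes nothing. The errors in (5.3) contribute null terms, by Lemma 3.3(b) and (5.4). Use (5.2), fix $x$, and apply Lemma 3.3(a). The result is the exact identity
$$\sum_j\sum_\pi\pi^*\Big(\prod_{B\in\pi}\big(\partial_B\varphi_j(0)\big)^{(B)}M_j^{e/\pi}\Big)=0\quad\text{in }\mathcal M_I, \tag{5.5}$$
valid for all $|e|>w-n$ and all $v_i\lessapprox1$.

### 5.5. These forms vanish

For a graph $\Gamma$ on $I$, let $J_\Gamma$ be the product of the ideals $\mathfrak a_{ii'}$ over its edges. We prove the following by downward induction on $r=n,\dots,1$.

**Claim $(r)$.** *If $|e|>w-r$ and $\Gamma$ contains a clique on $r$ vertices, then $J_\Gamma M_j^e=0$ for every $j$.*

Claim (1), for the graph with no edges, says that indices of weight $w$ are trivial. This is what remains to be proved.

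**The case $r=n$.** Induct on $|I|$. Choose vectors isolating $j$ in (5.5). This expresses $M_j^e$ through forms $\pi^*M_{j'}^{e/\pi}$ with $|\pi|<|I|$. If $\pi$ merges two vertices of the clique, then $J_\Gamma$ annihilates the image of $\pi^*$. Otherwise the clique survives in the quotient, and the induction hypothesis applies.

**The step from $r+1$ to $r$.** Let $\Gamma$ be complete $r$-partite. Adding an edge inside a part creates a clique on $r+1$ vertices. Hence
$$\mathfrak a_{ii'}J_\Gamma M_j^e=0\quad\text{if $i,i'$ lie in the same part and }|e|\ge w-r. \tag{5.6}$$
Apply this to $\rho^{(i)}-\rho^{(i')}$ and use (5.4). We may then move weight within a part, one unit at a time:

**(W)** For $\vartheta\in J_\Gamma$ and $|e|>w-r$, the form $\vartheta M_j^e$ depends on $e$ only through the total weights of the parts.

Suppose Claim $(r)$ fails for $M_j^e$. Enlarge the offending graph to a maximal $\Gamma$ with $J_\Gamma M_j^e\ne0$. By maximality and Proposition 4.1, two vertices $i,i'$ are nonadjacent exactly when $\mathfrak a_{ii'}J_\Gamma M_j^e=0$. This is an equivalence relation, since $\mathfrak a_{ii''}\subset\mathfrak a_{ii'}+\mathfrak a_{i'i''}$.

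So $\Gamma$ is complete multipartite. By Claim $(r+1)$ it has exactly $r$ parts. Since $|e|>n^2D$, some part $C$ has $e(C)\ge nD$.

Consider all $(j,e,\Gamma,C)$ such that $\Gamma$ is complete $r$-partite, $C$ is one of its parts, and
$$|e|>w-r,\qquad e(C)\ge nD,\qquad J_\Gamma M_j^e\ne0.$$
Choose one with $|I\setminus C|$ minimal.

Enlarge $C$ to a set $\tilde C$ of size $D'=\max(D,|C|)$. Distribute the weight $e(C)$ over $\tilde C$, giving each element at least $n$. Leave the other parts unchanged. Call the resulting index $\tilde e$ and the resulting complete $r$-partite graph $\tilde\Gamma$.

Fix $\vartheta\in J_{\tilde\Gamma}$. For every $j$ and every partition $\pi$ of $\tilde C$, extended by singletons outside $\tilde C$, put
$$F_{j,\pi}=\vartheta\,\pi^*M_j^{\tilde e/\pi}.$$
By (5.6), $\mathcal O$ acts on this form in the same way through every slot of $\tilde C$.

*The form $F_{j,\pi}$ depends on $\pi$ only through its number of blocks.* Suppose $\pi'$ is obtained by moving an element $i\ne0$ from a nonsingleton block $B$ to another block $B'$ in $\tilde C$. Identify the blocks of $\pi$ and $\pi'$, and choose a representative other than $i$ in each block.

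Let $\vartheta'$ be any product of generators $b^{(s)}-b^{(s')}$, one for each edge of $\tilde\Gamma$ between representatives. Its image $\bar\vartheta'$ is the same for both partitions. By (W),
$$\bar\vartheta'M_j^{\tilde e/\pi}=\bar\vartheta'M_j^{\tilde e/\pi'}.$$
By (5.6), this form is annihilated by $\mathfrak a_{BB'}$. By Lemma 3.4(b), its pullbacks under $\pi$ and $\pi'$ agree. The ideal generated by these $\vartheta'$ contains $J_{\tilde\Gamma}$, so $F_{j,\pi}=F_{j,\pi'}$.

Such moves connect all partitions with a given number of blocks. To see this, fix an anchor element, taking it to be $0$ if $0\in\tilde C$. Move elements into the anchor's block until all other blocks are singletons. Two further moves exchange any singleton with any non-anchor element of that block.

We may therefore write $F_{j,q}$ for the common value on partitions of $\tilde C$ with $q$ blocks.

*All $F_{j,q}$ vanish.* Let $1\le p\le D'$, and let $\pi_0$ be a partition of $\tilde C$ with $p$ blocks. Apply (5.5) to $\tilde e/\pi_0$. Use arbitrary coordinate vectors on these $p$ blocks. On the slots outside $\tilde C$, use one fixed unit vector $v$ with $|\partial_v\varphi_j(0)|\gtrapprox1$ for all $j$. Pull back by $\pi_0$ and multiply by $\vartheta$.

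A term whose partition merges elements of different parts vanishes, because then $\bar\vartheta=0$. Any other term that merges two elements outside $\tilde C$ vanishes by the minimality of $|I\setminus C|$. What remains is
$$\sum_j\sum_\pi\Big(\prod_{B\in\pi}\partial_B\varphi_j(0)\Big)\widehat F_{j,|\pi|}=0,\qquad\widehat F_{j,q}=\prod_{i\notin\tilde C}\big(\partial_v\varphi_j(0)\big)^{(i)}F_{j,q}.$$
Here $\pi$ runs over partitions of $\{1,\dots,p\}$, and scalars act through a slot of $\tilde C$.

By (2.1), these equations say exactly that $T_{D'}(0)\widehat F=0$. This matrix has a left inverse over $\mathcal O$, so $\widehat F=0$. The numbers $\partial_v\varphi_j(0)$ are units, so $F=0$.

Finally, choose $\pi$ so that each of its blocks in $\tilde C$ contains exactly one element of $C$. We have shown that $J_{\tilde\Gamma}\,\pi^*M_j^{\tilde e/\pi}=0$. By Lemma 3.4(a), $M_j^{\tilde e/\pi}$ is annihilated by a product of positive powers of the ideals $\mathfrak a_{ii'}$, taken over the edges of $\Gamma$.

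Proposition 4.1 removes the repeated factors, giving $J_\Gamma M_j^{\tilde e/\pi}=0$. By (W), $J_\Gamma M_j^e=0$, a contradiction.

This proves Claim $(r)$, and with it Theorems D, C and A. ∎

## 6. Proof of Theorem B

**(1) ⇒ (2).** By Theorem A, it suffices to exclude resonances. It is enough to do so near points where the $P_j'(t)$ are distinct. The derivatives $g_j=F_j'$ of a resonance satisfy
$$\sum_jg_j(x+P_j(t))\,\big(1,P_j'(t)\big)=0.$$
By (S), the complex analytic germs solving this system form a finite-dimensional space. The space is invariant under differentiation, as one sees by applying $\partial_x$. If it is nonzero, it contains an eigenvector $g_j(y)=c_j\exp(zy)$.

If $z=0$, then $\sum c_jP_j'=0$ and $\sum c_j=0$, so $c=0$.

If $z\ne0$, then $\sum c_j\exp(zP_j(t))=0$ for all complex $t$. The differences $P_i-P_j$ are nonconstant. So along a generic ray, one of the nonzero terms would dominate the others. Again $c=0$.

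**(2) ⇒ (3).** We use the frequency decomposition of [KO], together with compactness. Suppose that $s_\nu\to1$ and that the sets $E_\nu$ are counterexamples with $\mathcal H^{s_\nu}_\infty(E_\nu)\ge a$.

Frostman's lemma [M, Theorem 8.8] gives probability measures $\mu_\nu$ on $E_\nu$ with $\mu_\nu(J)\lesssim a^{-1}|J|^{s_\nu}$ for all intervals $J$. Along a subsequence they converge weakly to $f\,dx$, where $0\le f\lesssim1/a$ and $\int_0^1f=1$.

As $t\to0$,
$$\int\prod_jf(x+P_j(t))\,dx\longrightarrow\int f^{m+1}\ge1.$$
The $P_j$ are distinct by (2). So there is a smooth $\eta\ge0$, compactly supported where the points $x+P_j(t)$ are distinct, with $\Lambda_\eta(f,\dots,f)>0$.

We have $\|S_k\mu_\nu\|_\infty\lesssim_a2^{k(1-s_\nu)}$. Write $\Lambda_\eta(g)$ for $\Lambda_\eta(g,\dots,g)$. For large $\nu$, (1.1) gives
$$|\Lambda_\eta(S_{k+1}\mu_\nu)-\Lambda_\eta(S_k\mu_\nu)|\lesssim2^{-k\sigma}2^{k(m+1)(1-s_\nu)}\le2^{-k\sigma/2}.$$

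By compactness, there is $c_\nu>0$ such that at each point of $\operatorname{supp}\eta$, some $x+P_j(t)$ has distance at least $c_\nu$ from $E_\nu$. The kernel of $S_k$ decays rapidly, so $\Lambda_\eta(S_k\mu_\nu)\to0$ as $k\to\infty$. Summing the increments gives $|\Lambda_\eta(S_k\mu_\nu)|\lesssim2^{-k\sigma/2}$, uniformly in $\nu$.

Let $\nu\to\infty$ and then $k\to\infty$. We get $\Lambda_\eta(f)=0$, a contradiction.

**(3) ⇒ (1).** If the polynomials are dependent, every progression satisfies a fixed nontrivial equation $\sum_{j=0}^mc_jx_j=0$ with $\sum c_j=0$. Yavicoli [Y] proved that for any nontrivial real linear equation, there is a compact $K\subset\mathbb R$ of Hausdorff dimension one containing no solution in distinct points.

Let $s<1$, so that $0<\mathcal H^s_\infty(K)<\infty$. Some interval $J$ has $\mathcal H^s_\infty(K\cap J)\ge\frac12|J|^s$. Otherwise, summing over covers would give $\mathcal H^s_\infty(K)\le\frac12\mathcal H^s_\infty(K)$.

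The equation is invariant under affine maps. Rescaling $K\cap J$ to $[0,1]$ therefore contradicts (3) with $a=\frac12$. ∎
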